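# The four-point connectivities of critical percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the scaling limits of all four bulk four-point connection probabilities of critical site percolation on the triangular lattice, including the probability that four points lie in one cluster. Each is a sum over homotopy classes of curves in the four-punctured sphere. The summands are determined by Virasoro conformal blocks at central charge zero and an explicit spectral density.

## 1. Introduction

Consider critical site percolation on the triangular lattice of mesh $a$. Let $\pi_a$ be the probability that a black path joins $0$ to the unit circle, and put $h=5/96$. Camia [Cam] proved that $n$-point connection probabilities, divided by $\pi_a^n$, have Möbius covariant limits. The two-point limit is $C_*|x_1-x_2|^{-4h}$.

For four points there are four limits. We write $P_{1234}$ when all points lie in one black cluster, and $P_{12|34}$, $P_{13|24}$, $P_{14|23}$ when they lie in two distinct black clusters. The sum of the four is the four-point function of the density field. Camia and Feng [CF] proved that it has a logarithmic singularity.

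**Previous results.** Ang, Cai, Sun and Wu [ACSW1] computed the bulk three-point connectivity, proving the Delfino–Viti conjecture. The connectivities of four *boundary* points were computed in [Bd].

Four bulk points give the first correlation that depends on a modulus. They have been studied extensively by the non-rigorous conformal bootstrap, for example in [HJS, NRJ]. Recent physics papers derive disk two-point functions from SLE loops and from quantum gravity [JSW, CJSW]. The letter [Full] treats sphere four-point functions of loop models by field-theoretic arguments, and announces a gluing construction for configurations with a separating loop. To our knowledge, no formula for a bulk four-point connectivity of percolation has been proved.

### The result

Put the points at $(x_1,x_2,x_3,x_4)=(\infty,1,z,0)$, with the usual factor $|x_1|^{4h}$, and divide by $C_*^2$. Call the resulting functions $P_{1234}(z)$ and $P_{12|34}(z)$.

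**Blocks.** For $t>1/24$ let $V_t$ be the Virasoro Verma module of central charge $0$ and highest weight $-t$. By Kac's formula its Hermitian Shapovalov form is nondegenerate. Let $\psi_0$ be the highest weight vector, and define $\psi_n$ at level $n$ by

$$L_k\psi_n=(n-k-t+(k-1)h)\,\psi_{n-k}\qquad(k\ge1).\tag{1}$$

The conformal block is the formal series

$$\mathcal F_t(z)=z^{-t-2h}\sum_n\beta_n(t)z^n,\qquad \beta_n(t)=\langle\psi_n,\psi_n\rangle.$$

Let $\lambda(q)=16q-128q^2+\cdots$ be the modular lambda function on the unit disk $\mathbb D$, with local inverse $q(z)$. Set $t_k=k+\frac{11}{48}$, and define the rational numbers

$$c_{j,k}=[z^k]\Big(q(z)^j(1-z)^{-2/3}\sum_n\beta_n(t_k)z^n\Big).$$

**Spectral densities.** Throughout,

$$p=\tfrac13\sqrt{1-24t},\qquad w=2\cos\pi p,\qquad b=\sqrt{2/3},\qquad Q=b+b^{-1}.$$

Let $Y(u)=\Upsilon_b(\frac Q2+\frac u{2b})$, where $\Upsilon_b$ is the special function in the DOZZ formula. Put

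$$\Theta(p)=\mathrm{const}\cdot\frac{Y(p)^4\,Y(p+1)^2\,Y(p-1)^2}{Y(2p+\frac13)\,Y(2p-\frac13)},\qquad \Theta(\tfrac13)=1.$$

This is the square of an imaginary DOZZ constant. Define

$$A_{\rm sep}(t)=\frac{8\pi}{3p}\,\Theta(p)\,\frac{\tan\pi p}{4\cos^2\pi p-1},\qquad A_{\rm all}(t)=\frac{8\pi}{3p}\,\Theta(p)\Big(\tan\pi p-\tan\frac{3\pi p}4\Big).$$

Finally, let $\sigma(dz)=|z(1-z)|^{-4/3}d^2z$.

**Theorem 1.** *For $\bullet\in\{\mathrm{sep},\mathrm{all}\}$ there is a unique finite positive measure $\mu_\bullet$ on $\mathbb D$ with*

$$\int q^i\bar q^{\,j}\,d\mu_\bullet=\pi\sum_{k\ge0}A_\bullet(t_k)\,c_{i,k}\,c_{j,k}\qquad(i,j\ge0).\tag{2}$$

*The series converge absolutely. The image of $\mu_\bullet$ under $\lambda$ has a density $G_\bullet$ with respect to $\sigma$, and for almost every $z$,*

$$P_{12|34}(z)=G_{\rm sep}(z),$$

$$P_{1234}(z)=G_{\rm all}(z)+G_{\rm all}(1-z)+|z|^{-4h}G_{\rm all}(1/z).$$

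The other two connectivities follow by permuting the points. The moments determine the measure explicitly: $\mu_\bullet$ is the weak limit of the polynomial densities $\frac{N+1}{4\pi}\int(1-|q-q'|^2/4)^N\mu_\bullet(dq')$.

**Interpretation.** Expanding in $q$ and applying Mellin inversion term by term shows that (2) is the weak form of the bootstrap formula

$$G_\bullet(z)=\sum_{q:\,\lambda(q)=z}\ \frac1{2\pi i}\int_{1+i\mathbb R}A_\bullet(t)\,\mathcal F_t(q)\,\mathcal F_t(\bar q)\,dt.\tag{3}$$

We prove (2). We do not prove pointwise convergence of (3) or a discrete spectral expansion, and we have not compared (3) with the expressions in [Full].

Formal residues of (3) agree with the known results. The pole of $A_{\rm sep}$ at $t=0$ has residue $1$. At $t=-5/96$ the two densities have residues $\mp2\Theta(\frac12)$, and $2\Theta(\frac12)$ is the squared Delfino–Viti constant. At $t=-5/8$, $A_{\rm sep}$ has a double pole, which corresponds to the logarithm of [CF].

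**Method.** Section 3 proves a sewing formula for any conformally covariant random hull. Section 4 deduces $P_{12|34}$. When all four points lie in one cluster, no loop separates two of them from the other two. We then explore the cluster from $x_1$ until its unexplored part splits. An exact lattice identity shows that left and right splits are mirror images, and right splits can be sewn (Section 5). Section 6 computes their spectral density.

The Ward identities follow ideas of Friedrich–Werner, Bauer–Bernard and [CP, BJ]. A related triangular inversion of blocks appears in [CJSW]. The sum over homotopy classes is inspired by the identities of McShane and Mirzakhani.

## 2. Results used

A *pocket* of a loop or cluster is a component of its complement. $\mathrm{CR}$ denotes conformal radius, measured in the coordinate $1/z$ at infinity. We write $\doteq$ for equality up to a factor $c\Lambda^p$ with constants $c,\Lambda>0$.

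**(I1) Arms** [Nol]. We use RSW, quasi-multiplicativity and Reimer's inequality. The polychromatic two-arm exponent is $1/4$, and the six-arm exponent exceeds $2$.

In particular, suppose a marked point is required to have one arm. A second disjoint arm across an annulus of large modulus around it costs a factor tending to $0$, uniformly in $a$. We call this the *second-arm bound*.

**(I2) Scaling limit** [Smi, CN, LSW]. Crossing probabilities converge to Cardy's formula, and interfaces converge to $\mathrm{CLE}_6$. The radial exploration converges to radial $\mathrm{SLE}_6$, together with its black boundary arc and the components it cuts off. After uniformization, these statements hold along Carathéodory convergent sequences of lattice domains [BCL, KS]. The limits are conformally invariant and local.

**(I3) Marked points** [Cam, GPS]. Condition on an arm from a connected black set inside $B_\varepsilon(x)$. As $\varepsilon/\delta\to0$, the law outside $B_\delta(x)$ becomes independent of that set in total variation, uniformly in $a$. Also $\pi_a^{-1}\mathbb P(0\leftrightarrow\partial B_\varepsilon)\to\varepsilon^{-2h}$.

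Thus marked points can be replaced by small black disks. With (I2), this gives

$$\pi_a^{-1}\mathbb P(x\leftrightarrow\partial D)\to\mathrm{CR}(D,x)^{-2h},\qquad \pi_a^{-2}\mathbb P(x\leftrightarrow y\text{ in }D)\to F(D;x,y).$$

It also gives a finite limit measure $\mathbb P_{x,y}=\lim\pi_a^{-2}\mathbb P(x\leftrightarrow y;\,\cdot\,)$. These limits are conformally covariant, with a factor $|\phi'|^{2h}$ at each marked point. We have $F\le C_*|x-y|^{-4h}$, and we set $F=0$ unless $x,y\in D$.

**(I4) Exact formulas for $\mathrm{CLE}_6$.** Let $\nu$ be the intensity measure of the loops on the sphere.

(a) [SSW] If $D'$ is the pocket of $0$ in the outermost loop around $0$ in $D$, then $\mathbb E\,\mathrm{CR}(D',0)^{2t}=w^{-1}\mathrm{CR}(D,0)^{2t}$. Hence the loops around a point have density $1/(2\sqrt3\pi)$ on the logarithmic scale.

(b) [ACSW2] Restrict $\nu$ to loops separating $0$ from $\infty$. Let $r,r_\infty$ be the conformal radii of the pockets of these two points. By (a) and the electrical thickness formula, the law of $\log r$ under $(rr_\infty)^{2t}\nu$ is Lebesgue measure times

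$$\rho(t)=\frac{\sqrt3\,p}{2\pi\sin(3\pi p/2)}.$$

(c) [ACSW1] Take the points $0,1,\infty$. Let $r_i$ be the conformal radius of the outermost loop separating the $i$th point from the other two. Put $\alpha_p=Q-p/b$ and $\Gamma_p=\Gamma(1-p)\Gamma(1-3p/2)$. For $0<p_i<1/2$,

$$\mathbb E\prod_{i=1}^3r_i^{2t_i}\ \doteq\ \frac{\prod_i\Gamma_{p_i}\tan\pi p_i}{C^{\rm DOZZ}(\alpha_{p_1},\alpha_{p_2},\alpha_{p_3})}.$$

Here $t_i$ denotes the parameter corresponding to $p_i$, the symbol $\doteq$ applies in each variable, and $C^{\rm DOZZ}$ has coupling $\gamma=2b$.

The quantum gravity results needed for Lemma 7 are stated in its proof.

## 3. A sewing formula

A *hull* is a nontrivial continuum $K\subset\widehat{\mathbb C}\setminus\{0\}$ that contains $\infty$ and has connected complement $D$. Let $g:\mathbb D\to D$ be conformal with $g(0)=0$ and $r=g'(0)>0$. Put $f=g^{-1}$.

Let $m$ be a finite measure on hulls containing $1$. Call it *covariant* if

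$$\phi_*\big(m|_{K\subset O}\big)=|\phi'(1)\phi'(\infty)|^{2h}\,m|_{K\subset\phi(O)}$$

for every $O=\{|z|>\delta\}\cup\{\infty\}$ with $\delta<1$, and every conformal $\phi:O\to\widehat{\mathbb C}\setminus\{0\}$ fixing $1$ and $\infty$. Put $M_m(t)=\int r^{2t}dm$. By Koebe's theorem, $r\le4$.

The domain $D$ is simply connected and omits $1$ and $\infty$. So the germ $q(z)$ extends to a holomorphic map $q_D:D\to\mathbb D$ with $\lambda\circ q_D=\mathrm{id}$. Let $\mu_m$ be the image of the finite measure $m(dK)F(D;z,0)\sigma(dz)$ under $(K,z)\mapsto q_D(z)$. Then $\lambda_*\mu_m$ has $\sigma$-density $\int F(D;z,0)\,dm$.

A loop separating $0$ from $\infty$ also defines a hull, with $D$ its pocket at $0$. Put

$$J(t)=\int r_\infty^{2t}\,F(D;1,0)\,d\nu.$$

**Proposition 2.** *If $m$ is covariant, then, with absolute convergence,*

$$\int q^i\bar q^{\,j}d\mu_m=\sum_{k\ge0}\frac{2\pi M_m(t_k)J(t_k)}{\rho(t_k)}\,c_{i,k}c_{j,k}.$$

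*Proof.* **Step 1: varying the hull.** Write $L_u=\sum u_nL_n$ for $u(z)=\sum u_nz^{n+1}$, and let $\psi(z)=z^{-t-2h}\sum\psi_nz^n$.

The operators $L_n$, $n\ge0$, exponentiate to operators $U_f$ on $V_t$, indexed by germs with $f(0)=0<f'(0)$. Equation (1) and the commutation relations at central charge $0$ give

$$U_f\psi(z)=f'(0)^hf'(z)^h\psi(f(z)),\qquad U_fL_uU_f^{-1}=L_{(f'u)\circ f^{-1}}.\tag{4}$$

Define $B_K(\xi,\xi')=\langle U_f\xi,U_f\xi'\rangle$, linear in $\xi$. For vectors of levels $n,n'$, it is homogeneous of degree $2t-n-n'$ under dilations of $K$. By compactness of the class of normalized univalent maps, it is $O(r^{2t-n-n'})$.

Move $K$ by $z\mapsto z+\epsilon u(z)$, where $u=z^{1-k}$ or $u=z^{1-k}-z$, with $k\ge1$. The Schiffer–Goluzin variation formula gives, near $0$,

$$f_\epsilon=f+X\circ f-\epsilon uf'+O(|\epsilon|^2).$$

Here $X(v)=\sum_{|n|\le k}X_nv^{n+1}$ is tangent to the unit circle, so $X_{-n}=-\overline{X_n}$. The error is uniform for $r$ in compact subsets of $(0,\infty)$.

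By (4), the first variation of $U_f$ is $L_XU_f-\epsilon U_fL_u$. Since $L_X$ is anti-Hermitian, the Wirtinger derivative at $\epsilon=0$ is

$$\partial_\epsilon B_K(\xi,\xi')=-B_K(L_u\xi,\xi').\tag{5}$$

**Step 2: the Ward identity for $m$.** Let $\Psi=\sum\psi_n$. We claim that for $\xi,\xi'$ of level at most $t$,

$$\int B_K(\xi,\xi')\,dm=M_m(t)\,\langle\xi,\Psi\rangle\,\overline{\langle\xi',\Psi\rangle}.\tag{6}$$

Take $u=z^{1-k}-z$, and vectors of levels $n,n'$ with $n+k\le t$ and $n'\le t$. Apply covariance to $\chi(r/\delta)B_K(\xi,\xi')$, where $\chi$ is smooth, $0$ on $[0,1]$ and $1$ on $[2,\infty)$.

The covariance factor has derivative $(1-k)h$. Since $\partial_\epsilon\log r=O(r^{-k})$, differentiating the cutoff contributes $O\big(\int_{r\le2\delta}r^{2t-n-k-n'}dm\big)$. This tends to $0$ with $\delta$. So (5) gives

$$\int B_K(L_{-k}\xi,\xi')\,dm=\int B_K\big((L_0+(k-1)h)\xi,\xi'\big)\,dm.$$

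By (1), $\langle\cdot,\Psi\rangle$ satisfies the same recursion. Also $B_K$ is Hermitian and $B_K(\psi_0,\psi_0)=r^{2t}$. This proves (6).

**Step 3: the Ward identity for $\nu$.** Now let $\chi\ge0$ be smooth and compactly supported, with integral $1$. Put $\nu_t=\chi(\log r)\,r_\infty^{2t}\,\nu$. We claim that, in the module $V_{t+n}$,

$$\int B_K(\psi_n,\psi_n)\,d\nu_t=\rho(t)\,1_{n=0}.\tag{7}$$

For $n=0$ this is (I4b). Let $n\ge1$. By locality, $r_\infty^{2t}\nu$ is invariant under $z\mapsto z+\epsilon z^{1-k}$. For $\xi$ of level $n-k$, equation (5) therefore gives

$$\int B_K(L_{-k}\xi,\psi_n)\,d\nu_t=\int\chi'(\log r)\,(\partial_\epsilon\log r)\,B_K(\xi,\psi_n)\,r_\infty^{2t}\,d\nu.$$

The function $(\partial_\epsilon\log r)B_K(\xi,\psi_n)r_\infty^{2t}$ is bounded and dilation invariant. So the right side is a multiple of $\int\chi'=0$. The vectors $L_{-k}\xi$ span level $n$, which proves (7).

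**Step 4: a positive triangular system.** From now on $s,t\in\{t_0,t_1,\dots\}$. Let $\Phi$ be $z^{-2/3}$ times a function holomorphic in $D$. Since $t_k+2h-1=k-\frac23$, we can expand on all of $\mathbb D$:

$$r^{-h}g'(v)^{1-h}\Phi(g(v))=\sum_s\Phi^K_s\,v^{s+2h-1}.$$

The function $F(\mathbb D;v,0)$ is radial. Covariance of $F$ and Parseval's identity give

$$\int_DF(D;z,0)|\Phi|^2d^2z=\sum_sF_s|\Phi^K_s|^2,\qquad F_s=\int_{\mathbb D}F(\mathbb D;v,0)|v|^{2s+4h-2}d^2v.\tag{8}$$

Let $\xi_s=\operatorname{Res}_{z=0}\Phi(z)\psi(z)\in V_s$. Its levels are less than $s$. By (4) and invariance of residues, $U_f\xi_s=\sum_n\Phi^K_{s-n}\psi_n$. Hence

$$B_K(\xi_s,\xi_s)=\sum_{0\le n\le s-t_0}\beta_n(s)\,|\Phi^K_{s-n}|^2.$$

This system is unitriangular. Its inverse has the form

$$|\Phi^K_s|^2=\sum_{t\le s}\kappa(s,t)\,B_K(\xi_t,\xi_t),\tag{9}$$

with coefficients $\kappa(s,t)$ that depend on neither $K$ nor $\Phi$.

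First take $\Phi=z^{t+2h-1}$, so that $\xi_{t+n}=\psi_n$. By (7) and (9),

$$\rho(t)\kappa(s,t)=\int|\Phi_s^K|^2d\nu_t\ \ge0.$$

Integrate (8) against $\nu_t$ and substitute $K\mapsto K/z$. This gives

$$\rho(t)\sum_sF_s\,\kappa(s,t)=\int r_\infty^{2t}F(D;1,0)\int\chi(\log r+\log|z|)\frac{d^2z}{|z|^2}\,d\nu=2\pi J(t).$$

Next take $\Phi=H(q_D(z))\,(z(1-z))^{-2/3}$ with $H$ a polynomial. Its germ at $0$ does not depend on $K$. By (6) and (9),

$$\int|\Phi^K_s|^2dm=\sum_{t\le s}\kappa(s,t)\,M_m(t)\,|\operatorname{Res}\Phi\mathcal F_t|^2.$$

All terms are nonnegative, so (8) and Tonelli's theorem yield

$$\int|H|^2d\mu_m=\sum_t\frac{2\pi M_m(t)J(t)}{\rho(t)}\,|\operatorname{Res}\Phi\mathcal F_t|^2.$$

For $H=q^j$ and $t=t_k$ the residue is $c_{j,k}$. Polarization and Cauchy–Schwarz finish the proof. ∎

## 4. Two clusters

Under $\mathbb P_{\infty,1}$, let $D$ be the pocket of $0$ for the cluster of $\infty$ and $1$. Let $m_0$ be the law of its complement. By (I2) and (I3), $m_0$ is covariant. Write $M=M_{m_0}$, so $M(0)=C_*$.

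**Lemma 3.** *For $t>0$,*

$$M(t)\doteq\frac{\Gamma_p\tan\pi p}{C^{\rm DOZZ}(\alpha_{1/2},\alpha_{1/2},\alpha_p)},\qquad M(t)^2=\frac{C_*^2\,\Theta(p)\sin\pi p}{2\sqrt3\cos^2\pi p\,\sin(3\pi p/2)},\tag{10}$$

*and $J(t)=2M(t)\,w/(w^2-1)$.*

*Proof.* In (I4c), weight the loops at $\infty$ and $1$ by $(r_1r_2)^{2t'}$, and let $t'\downarrow-h$. The total mass grows like $(t'+h)^{-2}$.

If one of these loops has diameter at least $\delta$, then a small conformal radius forces two arms of different colours. Since $1/4>2h$, this part of the mass is $O_\delta((t'+h)^{-1})$. So under the normalized weighted law both loops shrink to points.

Given the two small loops, the outside is percolation conditioned to join them. By colour symmetry and (I3), its law tends to $\mathbb P_{\infty,1}/C_*$. The first formula in (10) now follows from (I4c) and analytic continuation in $t$.

The DOZZ formula and the shift relations for $\Upsilon_b$ give

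$$C^{\rm DOZZ}(\alpha_{1/2},\alpha_{1/2},\alpha_p)\doteq\frac{\Upsilon_b(p/b)}{Y(p)^2Y(p+1)Y(p-1)},$$

$$Y(2p+\tfrac13)Y(2p-\tfrac13)\doteq\frac{\Gamma(p)\Gamma(3p/2)}{\Gamma_p}\,\Upsilon_b(p/b)^2.$$

These imply the second formula in (10) up to a factor $c\Lambda^p$. Since $M$ is analytic at $t=1/24$, it is even in $p$, so $\Lambda=1$. The value at $t=0$ fixes $c$.

To compute $J$, number the loops separating the cluster of $0$ and $1$ from $\infty$ as $\eta_1,\eta_2,\dots$, starting at the cluster. By Möbius covariance and (I4a),

$$\mathbb P_{0,1}\big[r_\infty(\eta_j)^{2t}\big]=M(t)\,w^{1-j}.$$

The loops that are white on the side of $0$ are those with $j$ even. Such loops have intensity $\nu/2$, and the percolation in their pocket at $0$ is unconditioned. Summing over even $j$ gives $J/2=Mw/(w^2-1)$. ∎

By Lemma 3, the coefficient in Proposition 2 equals

$$\frac{2\pi M_mJ}\rho=\pi C_*^2\cdot\frac{8\pi}{3p}\,\Theta(p)\tan\pi p\cdot\frac{M_m}{(w^2-1)M}.\tag{11}$$

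Given the cluster of $x_1$ and $x_2$, the sites outside it and not adjacent to it are unconditioned. By (I3) and dominated convergence,

$$C_*^2P_{12|34}(z)=\int F(D;z,0)\,dm_0.$$

Proposition 2 and (11) prove the first half of Theorem 1, with $\mu_{\rm sep}=\mu_{m_0}/C_*^2$. Uniqueness follows from the Stone–Weierstrass theorem.

## 5. One cluster

On the lattice we keep the points at finite positions, and we apply Möbius covariance after taking limits. Replace $x_1$ by a black disk of radius $\varepsilon$, the *source*.

We divide probabilities by $\pi(\varepsilon)=\mathbb P(B_\varepsilon\leftrightarrow\partial B_1)$, and by $\pi_a$ for each other point required to be connected. We then let $a\to0$ and $\varepsilon\to0$, in this order. By (I3) this reproduces $P_{1234}$ and $\mathbb P_{x_1,x_2}$. An event is *negligible* if its normalized probability tends to $0$.

### 5.1 The exploration

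View sites as hexagons. Let $D_n$ be the component of unrevealed sites containing the target $x_4$. The *tip* is a corner of $\partial D_n$ touching exactly one hexagon $y$ of $D_n$. It starts at a uniformly chosen angle on the source.

At each step, reveal $y$. Components not containing the target are *cut off*, on the left or on the right of the tip. The hexagon $y$ contributes one arc to $\partial D_{n+1}$. The new tip is the left end of that arc if $y$ is black, and the right end if $y$ is white.

By induction, $\partial D_n$ consists of a black arc on the right of the tip, connected to the source, and a white arc on its left. The exploration is *killed* at the time $\zeta$ when the black arc disappears. Then $D_\zeta$ is the lattice pocket of the target for the cluster of the source. If the target is revealed, stop and put $D_\zeta=\emptyset$.

A *free cluster* is a component of the black sites of $D_n$. Two consecutive neighbours of $y$ lie outside $D_n$. The other four form a row, which contains at most two runs of black sites. So deleting $y$ from its free cluster leaves at most two components, a left one and a right one.

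**Lemma 4.** *The normalized law of the killed exploration has a limit $\mathbf Q_{x_1}$. It is conformally covariant, with factor $|\phi'(x_1)|^{2h}$, up to the exit from any simply connected neighbourhood of $x_1$ that omits the target.*

*Proof.* Send the target to infinity. As $a\to0$ we obtain radial $\mathrm{SLE}_6$. The harmonic angle of the black arc solves $d\vartheta=\cot(\vartheta/2)\,ds+\sqrt6\,dB_s$, reflected at $2\pi$ and killed at $0$. This diffusion has discrete spectrum and principal eigenvalue $5/48=2h$ [LSW, SSW].

The initial tip is asymptotically uniform for harmonic measure. By rotation invariance, at any fixed capacity the tip is then uniform and independent of $\vartheta$. By the spectral gap, $\varepsilon^{-2h}$ times the killed law of $\vartheta$ converges in total variation. The Markov property gives convergence of the driving function after every fixed capacity, and hence of the hulls. In particular $\pi(\varepsilon)\sim c\,\varepsilon^{2h}$.

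By locality, $\phi$ maps the exploration from $B_\varepsilon(x_1)$ to the exploration from $\phi(B_\varepsilon(x_1))$. This set has capacity $(1+o(1))|\phi'(x_1)|\varepsilon$, and the tip is again asymptotically uniform. The same argument gives the same limit, multiplied by $|\phi'(x_1)|^{2h}$. ∎

Let $T$ be the time at which $x_2$ is cut off. Restrict $\mathbf Q_{x_1}$ to the event that $T<\zeta$ and $x_2$ is cut off on the right, in a component $Z$. Weight this measure by $\mathrm{CR}(Z,x_2)^{-2h}$. The boundary of $Z$ is black, so this weight is the normalized probability that $x_2$ is joined to the source. The weighted measure is therefore finite.

For $(x_1,x_2,x_4)=(\infty,1,0)$, let $m_T$ and $m_\zeta$ be the resulting laws of the complements of $D_T$ and $D_\zeta$. By Lemma 4, **both are covariant**. Write $M_T,M_\zeta$ for their moments.

### 5.2 Right splits

We treat two cases together. Call a connected set *good* if

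- (four-point case) it contains $x_3$ and $x_4$;
- (three-point case) it *surrounds* $x_4$, that is, separates $x_4$ from the source.

A *right split* is a step before $\zeta$ at which a free cluster breaks into a left component containing $x_2$ and a good right component. A *left split* is the same with the sides exchanged.

**Lemma 5.** *Up to a negligible event, a right split occurs if and only if both of the following hold:*

1. *$x_2$ is joined to the source and is cut off on the right at a time $T<\zeta$;*
2. *$D_T$ has a good free cluster adjacent to the black arc.*

*Proof.* Discard the event that, after step $T$, the unrevealed black component of $x_2$ or a good free cluster is adjacent to the site revealed at that step. This event requires an arm from a site determined by the past, so it is negligible by RSW.

Suppose a site $y$ splits a free cluster into $C^l$ and $C^r$. Let $c$ be the place where $y$ touches $C^r$. While $c\in\partial D_n$ and $C^r$ is untouched, let $I_n$ be the boundary arc running rightwards from the tip to $c$.

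Each revealed site is adjacent to the black site just right of the tip. New black sites are inserted on the right of the tip, and new white sites on its left. By induction, $I_n$ consists of sites of $C^l\cup\{y\}$. It also contains every contact of a revealed site of $C^l\cup\{y\}$ with $C^l\cap D_n$. Consequently $C^r$ is not touched while any site of $C^l$ remains in $D_n$.

After a right split, $C^r$ cannot be cut off while it is untouched. So $x_2\in C^l$ is cut off first. A component cut off on the left does not meet $I_n$, so a piece of $C^l$ inside it must be adjacent to the site just revealed. We discarded that case. Hence 1 and 2 hold, with the good cluster $C^r$.

Conversely, assume 1 and 2. By the second-arm bound at $x_1$, the point $x_2$ and the good cluster initially lie in one free cluster. So a split occurs by time $T$.

If it were a left split, then $x_2\in C^r$. Cutting off $C^r$ on the right removes $c$, and hence all of $I_n$. The good cluster, which is a piece of $C^l$, would then be adjacent to the site revealed at time $T$. We discarded that case too. ∎

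A free cluster of $D_T$ containing the target survives in $D_\zeta$ exactly when it is not adjacent to the black arc. Apply the Markov property at $T$ and at $\zeta$. In the four-point case, the normalized probability of a right split then converges to

$$R(z)=\int F(D;z,0)\,d(m_T-m_\zeta).\tag{12}$$

Here $F$ is bounded, and the weight at $x_2$ is uniformly integrable by the second-arm bound.

### 5.3 An exact identity, and mirror symmetry

Let $S$ be a finite connected set of sites away from the source. Consider the lattice triangles with no vertex in $S$. Let $\Omega$ be the union of those joined to the source through edges of such triangles. Assume that the target is outside $\Omega$.

The boundary of $\Omega$ is a simple circuit of neighbours of $S$, which we call *walls*. Across each boundary edge lies a triangle whose third vertex is in $S$.

Give each history of the exploration a weight equal to its probability times $2^{\#\{\text{revealed walls}\}}$. Let $W(S,e)$ be the total weight of the unkilled histories that end when the tip first leaves $\Omega$, through the edge $e$.

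For $S$ to be a free cluster, its revealed neighbours need not be white. Therefore

$$\mathbb P\big(\text{the tip first leaves }\Omega\text{ through }e\text{ before }\zeta,\text{ and }S\text{ is then a free cluster}\big)=\mathbb P(S\text{ is a cluster})\,W(S,e).\tag{13}$$

**Lemma 6.** *There is a constant $c_W\in[1,2]$ such that*

$$W(S,e)=(c_W+o(1))\,\pi(\varepsilon)\,\mathrm{CR}(\Omega,x_1)^{-2h},$$

*uniformly in $(S,e)$ with $\mathrm{CR}(\Omega,x_1)\ge\delta$. The same holds for the total weight of the unkilled histories that stay in $\Omega$ and are about to reveal a given wall.*

*Proof.* The revealed walls cut $\partial\Omega$ into arcs. Each revealed wall touches $S\subset D_n$, so it stays on $\partial D_n$. By planarity the tip lies between two consecutive revealed walls. It thus *faces* one of the arcs, and the next wall to be revealed lies in that arc.

Revealing an interior site of $\Omega$ does not change the faced arc. Revealing a wall cuts that arc in two, and the two colours make the tip face the two halves. When the faced arc is a single edge, the tip has crossed that edge.

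So in a history leaving through $e$, the first wall $u$ may have either colour. Every later wall has a forced colour: white on the left of $e$ and black on its right. Each wall colour carries weight $1$, and interior sites keep their usual probabilities.

If $u$ is black, it stays on $\partial D_n$ and no killing occurs. If $u$ is white, the exploration survives exactly when an unrevealed black path in $\Omega$ joins the black arc to the walls on the right of $e$. Let $\mathrm{Cr}$ be the conditional probability of this crossing. Then

$$W(S,e)=\mathbb E\big[1_{\{\text{a wall is reached before }\zeta\}}(1+\mathrm{Cr})\big],$$

apart from the negligible event that $u$ is an endpoint of $e$.

Map $(\Omega,x_1,e)$ to $(\mathbb D,0,1)$. By (I2) and Lemma 4, the normalized expectation converges to $\mathrm{CR}(\Omega,x_1)^{-2h}$ times its value $c_W$ in the disk. Carathéodory compactness and Koebe distortion give uniformity.

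For the last statement, let $y$ be the given wall, and take $e$ to be the edge just left of $y$. Unless $u=y$, a history leaving through $e$ reveals $y$ and finds it black. Its continuations then have total weight $1$. The event $u=y$ is negligible. ∎

Apply (13) to the free cluster $S$ just before a split. Whether the split is left or right depends only on $(S,e)$ and the marked points.

We may restrict to $\mathrm{CR}(\Omega,x_1)\ge\delta$, with an error that vanishes as $\delta\to0$. To see this, suppose $S$ comes within $\delta$ of $x_1$. If the tip is within $\sqrt\delta$ of $x_1$, the two components give two disjoint arms from scale $\sqrt\delta$ to scale $1$. Otherwise $S$ and the revealed black path give two disjoint arms from scale $\delta$ to scale $\sqrt\delta$. The second-arm bound applies in both cases.

Complex conjugation preserves $\mathbb P(S\text{ is a cluster})$ and conformal radii, and it exchanges left and right. So (13) and Lemma 6 give:

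> **Mirror symmetry.** In the limit, left splits at the points $(x_i)$ have the same mass as right splits at $(\bar x_i)$. In the three-point case this remains true with the bounded weight $r^{2t}$, where $r$ is the conformal radius of the pocket of $x_4$ for $S$.

Suppose $x_2,x_3,x_4$ are joined to the source. Up to a negligible event, they start in one free cluster. At a unique step before $\zeta$, one of them is split from the other two, on one of the two sides. Conversely, such a split implies that all three are joined to the source. Before the split, the choice of target among the three points does not matter.

Summing over the three pairings and the two sides, and using Möbius covariance, we obtain

$$P_{1234}(z)=G(z)+G(1-z)+|z|^{-4h}G(1/z),\qquad G(z)=\frac{R(z)+R(\bar z)}{C_*^2}.\tag{14}$$

## 6. The spectral density

It remains to compute $M_T-M_\zeta$. We work in the three-point case with $t>0$. Let $E_R(t)$ and $E_L(t)$ be the limiting masses of right and left splits, weighted by $r^{2t}$.

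### 6.1 A renewal identity

Let $D'$ be the pocket of $x_4$ for the outermost free cluster of $D_T$ surrounding $x_4$. It is bounded by the second loop around $x_4$ in $D_T$. By (I4a), the total mass of $\mathrm{CR}(D',x_4)^{2t}$ is $w^{-2}M_T$.

If that cluster is adjacent to the black arc, then $D'=D_\zeta$. By Lemma 5 this case contributes $E_R$. Otherwise the cluster is also the outermost one in $D_\zeta$, and this case contributes $w^{-2}(M_\zeta-E_R)$. Therefore

$$M_T-M_\zeta=(w^2-1)\,E_R.\tag{15}$$

In particular $E_R$ is a Möbius covariant function of three points, so it is unchanged by conjugation. Mirror symmetry gives $E_L=E_R$.

### 6.2 Openings

Suppose $x_2$ is joined to the source. By RSW, up to a negligible event, its free cluster initially surrounds $x_4$. Let $y$ be the site whose deletion first destroys this property. If the deletion leaves two components, we have a left or right split. If it leaves one component $S$, call the step an *opening*. Writing $E_O$ for the weighted mass of openings, we have

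$$M=E_O+2E_R.\tag{16}$$

At an opening, $S$ contains $x_2$. The point $x_4$ lies in the same component of $S^c$ as the source, but outside $\Omega(S)$. For such an $S$, exactly one wall $y$ has the property that $S\cup\{y\}$ surrounds $x_4$.

An opening with remainder $S$ occurs exactly when all of the following hold:

- the exploration reaches this $y$ before $\zeta$, without touching $S$;
- $S\cup\{y\}$ is black;
- the other unrevealed neighbours of $S$ are white.

No further condition is needed at $y$. Its row of four neighbours contains two runs of $S$, so the other sites of that row are neighbours of $S$.

As in (13), the probability of this event is $\mathbb P(S\text{ is a cluster})$ times the weight in the last statement of Lemma 6. Small values of $\mathrm{CR}(\Omega,x_1)$ are handled as in Section 5.3. When $y$ is near $x_1$, the white boundary of the pocket of $x_4$ supplies the second arm.

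Now sum over the interface loop that bounds $S$ on the side of $x_1$. By the six-arm bound, the condition on $S$ converges to the following event $\mathcal E$: the loop separates $x_2$ from $x_1$ and $x_4$, and the points $x_1,x_4$ lie in different pockets.

Given the loop, (I3) computes the probability that $x_2$ is joined to it. With $r_i$ the conformal radius of the pocket of $x_i$, we get

$$E_O(t)=\tfrac12c_WN(t),\qquad N(t)=\int_{\mathcal E}r_1^{-2h}\,r_2^{-2h}\,r_4^{2t}\,d\nu.\tag{17}$$

**Lemma 7.** *For $\frac14<p<\frac13$,*

$$C^{\rm DOZZ}(\alpha_{1/2},\alpha_{1/2},\alpha_p)\,N(t)\doteq\Gamma_p\tan(3\pi p/4).$$

*Proof.* We use four facts about $\sqrt{8/3}$-Liouville quantum gravity. Every surface is weighted by $e^{-\text{area}}$.

- **Marking** [AHS, KRV]. On a quantum disk $(D,\varphi)$, the measure $\mathsf m_p=\mathrm{CR}(D,z)^{2t}e^{\alpha_p\varphi}d^2z$ is independent of the embedding, because $\frac{\alpha_p}2(Q-\frac{\alpha_p}2)=1+t$. By uniform embedding and Girsanov's theorem, marking a point by $\mathsf m_p$ creates a Liouville insertion $\alpha_p$. Three insertions on the quantum sphere have mass proportional to $C^{\rm DOZZ}$.
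- **Welding** [ACSW2]. An independent $\nu$-loop cuts the quantum sphere into two generalized quantum disks, with law $c\int_0^\infty L\;\mathrm{GQD}(L)\otimes\mathrm{GQD}(L)\,dL$.
- **Looptrees** [DMS, AHSY, ACSW2]. A generalized disk is a $3/2$-stable looptree of quantum disks, which are the pockets. Seen from a marked pocket of boundary length $\ell$, the rest is a forest. The forest is coded by a spectrally positive $3/2$-stable process run until it hits $-\ell$. Time is the generalized length $L$, and the jumps are the boundary lengths of the pockets.
- **FZZ formula** [ARS]. In suitable length units, a quantum disk of length $\ell$ has $\mathbb E\,e^{-\text{area}}=(1+\ell)e^{-\ell}$. The weighted length density of a disk marked by $\mathsf m_p$ is $\doteq\frac{\Gamma(1-p)}{\Gamma(3p/2)}\,\ell^{-1}K_{3p/2}(\ell)$, where $K$ is the modified Bessel function.

Mark $x_1,x_2,x_4$ on the loop-decorated sphere by $\mathsf m_{1/2},\mathsf m_{1/2},\mathsf m_p$, and restrict to $\mathcal E$. The Seiberg bounds hold, so the total mass is a constant times the left side of the lemma. We now compute the same mass from the welding.

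Insert a weight $e^{-xL}$. A forest on length $\ell$ then has weight $e^{-s\ell}$. The exponential martingale of the stable process gives

$$x\ \propto\int_0^\infty\big((1+\ell)e^{-(1+s)\ell}-1+s\ell\big)\,\ell^{-5/2}d\ell\ \propto\ (2s-1)\sqrt{1+s}.$$

After choosing the unit of $L$, this reads $x=\cosh\theta$ and $s=\cosh(2\theta/3)$.

A tree with a point marked by generalized length has weight $s'(x)\propto\sinh(2\theta/3)/\sinh\theta$. We also use

$$\int_0^\infty e^{-\ell\cosh u}K_v(\ell)\,d\ell=\frac{\pi\sinh vu}{\sin\pi v\,\sinh u}.\tag{18}$$

By (18) and the FZZ formula, a forested pocket with an $\mathsf m_p$-point and a boundary root has weight

$$b_p\doteq\Gamma_p\,\frac{\sinh p\theta}{\sinh(2\theta/3)}.$$

By the compensation formula for the jumps, a rooted tree with an $\mathsf m_p$-point has weight $s'b_p$.

Consider first the side of $x_2$. Absorb the factor $L$ in the welding formula by rooting this side. Its Laplace transform is then $s'b_{1/2}\propto\sinh(\theta/2)/\sinh\theta$. By (18), its length density is proportional to

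$$K_{1/2}(L)=\int_0^\infty e^{-L\cosh\theta}\cosh(\theta/2)\,d\theta.$$

On the other side, $x_4$ lies in a tree attached to the pocket of $x_1$. By the Palm formula, the Laplace transform of that side is proportional to $b_{1/2}\,s'\,b_p$. So the total mass is proportional to

$$\int_0^\infty\cosh(\theta/2)\,b_{1/2}\,s'\,b_p\,d\theta\ \doteq\ \Gamma_p\int_0^\infty\frac{\sinh p\theta}{\sinh(2\theta/3)}\,d\theta=\frac{3\pi}4\,\Gamma_p\tan\frac{3\pi p}4.\qquad∎$$

### 6.3 End of the proof of Theorem 1

By (10), (17) and Lemma 7,

$$E_O/M=c\,\Lambda^p\cot(\pi p)\tan(3\pi p/4).$$

The functions $E_O$ and $M$ are analytic for $\operatorname{Re}t>0$, so the identity extends to all $t>0$. Evenness in $p$ forces $\Lambda=1$.

To find $c$, let $t\to\infty$, so that $p$ is imaginary. In vertical strips, Stirling's formula for $\Upsilon_b$ reads

$$\log\Upsilon_b(Q/2+x)=\tfrac12x^2\log(-x^2)-\tfrac32x^2+O(\log|x|).$$

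It gives $\Theta=16^{2t}t^{O(1)}$. Hence, by (10),

$$M(t)=16^te^{-(5/4+o(1))\pi|p|}.$$

On the other hand, (15) and $r\le4$ give

$$E_R\le\frac{M_T}{w^2-1}=O\big(16^te^{-2\pi|p|}\big).$$

So $E_R/M\to0$, and (16) gives $E_O/M\to1$. Since $\cot(\pi p)\tan(3\pi p/4)\to1$, we conclude that $c=1$. Now (15) and (16) give

$$\frac{2(M_T-M_\zeta)}{(w^2-1)M}=1-\cot\pi p\,\tan\frac{3\pi p}4.\tag{19}$$

Put $\mu_{\rm all}=2(\mu_{m_T}-\mu_{m_\zeta})/C_*^2$. This measure is positive, because $D_\zeta\subset D_T$, the function $F$ increases with the domain, and $q_{D_\zeta}$ is the restriction of $q_{D_T}$. By Proposition 2, (11) and (19), its moments are given by (2) with $A_{\rm all}$.

These moments are real, so $\mu_{\rm all}$ is invariant under conjugation. By (12), its image under $\lambda$ has density $G_{\rm all}=2R/C_*^2$. Hence $R(\bar z)=R(z)$ almost everywhere, and (14) is the stated formula for $P_{1234}$. ∎
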